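\documentclass{article}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,left=2cm,right=2cm,bottom=3cm]{geometry}
\usepackage{indentfirst}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Per}{\mathcal{P}}
\newcommand{\dd}{\,\mathrm{d}}

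\title{Harmonic measures, real Frobenius and Griffiths' boundedness conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We disprove the conjecture, made by Griffiths in 1970, that the image of the lifted period map of an algebraic family embeds in a bounded domain. For smooth quintic surfaces, and for infinitely many families of hypersurfaces in each even dimension, every bounded holomorphic function on this image is constant. The proof uses harmonic measures on a flat bundle whose fibre is a space of holomorphic functions, and combines them with complex conjugation. We also treat the version of the conjecture that asks for a simultaneous normalization of the period matrices. When the monodromy is a lattice, such a normalization exists only over Hermitian symmetric domains. This determines all the universal families of hypersurfaces that admit one.
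\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{From Siegel and Bers to Griffiths' conjecture}

The period matrices of all marked curves of genus $g$ can be normalized at once, and a Cayley transform then places them in a bounded domain. Bers proved that Teichm\"uller space is itself a bounded domain \cite{Bers60}. The periods of abelian varieties and of polarized K3 surfaces are bounded as well, since their period domains are Hermitian symmetric.

In higher weight the period domain $\DD$ usually contains compact subvarieties of positive dimension \cite{GS69}. In the non-classical case any two of its points are joined by a chain of these \cite{GRT14}, so all holomorphic functions on $\DD$ are constant. A period map is transverse to these subvarieties, and in many ways it behaves like a map to a bounded domain. Let $\mathcal X\to S$ be a smooth polarized projective family over a smooth connected quasi-projective base, and let $\Per\colon\widetilde S\to\DD$ be its period map, lifted to the universal cover. In his survey of open problems, Griffiths proposed the following.

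\begin{conjecture}[{Griffiths \cite[(10.1)]{Gri70a}}]\label{conj:griffiths}
The image $\Per(\widetilde S)$ embeds in a bounded domain of a complex Euclidean space.
\end{conjecture}

We use the formulation recalled by Liu and Shen in \cite{LS26b}. There are two natural ways to make it precise.
\begin{itemize}
\item A \emph{bounded realization} is a bounded injective map $j\colon\Per(\widetilde S)\to\CC^k$ such that $j\circ\Per$ is holomorphic. Every holomorphic embedding of the image in a bounded domain gives one.
\item A \emph{simultaneous normalization} is a choice of constant subspaces $W_p$, one for each $p$, such that $W_p$ is complementary to the Hodge subspace $F^p(z)$ for every $z\in\widetilde S$. It exists whenever the image lies in one big Schubert cell of the compact dual. The concrete form of the conjecture asks for the image to be bounded in such a cell.
\end{itemize}

The neighbouring Conjecture (10.5) of the same survey, on the algebraicity of period images, was proved by Bakker, Brunebarbe and Tsimerman \cite{BBT23}. A proof of Conjecture~\ref{conj:griffiths} was announced in \cite{LS15} and later withdrawn, see \cite{LS26b}. A partial solution was announced in \cite{LS26a}.

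We show that the conjecture fails under both interpretations. Our treatment of normalizations draws on the work of Yu and Zhang \cite{YZ26} on the equality case of the inequality of Eskin, Kontsevich, M\"oller and Zorich \cite{EKMZ18}. Building on Garnett \cite{Gar83} and Daniel--Deroin \cite{DD19}, they integrate the Laplacian of a bounded potential against a harmonic measure on a flat projective bundle. The gap between a Lyapunov exponent and a degree then becomes the mass of a positive form, and the vanishing of this mass restricts the support of the measure. For lattice monodromy they deduce transversality to an entire compact orbit of the Lie group, which leads to Hermitian domains. The first half of this argument resembles ours against bounded realizations, and we use the second half against simultaneous normalizations.

\subsection{A Liouville theorem for monodromy covers}

Let $\Gamma$ be the monodromy group of the family. The period map factors through the \emph{monodromy cover} $Y\to S$, the connected regular covering with deck group $\Gamma$. We call a connected complex manifold \emph{Liouville} if all bounded holomorphic functions on it are constant. If $Y$ is Liouville and $\Per$ is not constant, then there is no bounded realization.

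If the family is defined over $\RR$, complex conjugation on the fibre over a real point acts on cohomology by an involution $F_\infty$, the \emph{real Frobenius}.

\begin{theorem}[Theorem~\ref{thm:frobenius}]\label{thm:intro-A}
Suppose that the polarized family is defined over $\RR$ and that its base has a real point. If $F_\infty$ or $-F_\infty$ belongs to $\Gamma$, then $Y$ is Liouville.
\end{theorem}

Let $U_{n,d}$ be the space of smooth hypersurfaces of degree $d$ in $\PP^{n+1}$. For even $n$, we form the following sum of their Hodge numbers:
\begin{equation}\label{eq:N}
N(n,d)=h^{n/2+1,\,n/2-1}+h^{n/2+3,\,n/2-3}+\cdots.
\end{equation}

\begin{theorem}[Theorem~\ref{thm:hypersurfaces} \& Corollary~\ref{cor:pencils}]\label{thm:intro-B}
Let $n\geqslant2$ be even, let $d\geqslant4$, and suppose that $N(n,d)$ is even. Then the period map of $U_{n,d}$ is not constant and its monodromy cover is Liouville. The same holds for a general real pencil in $U_{n,d}$. In particular, Conjecture~\ref{conj:griffiths} is false.
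\end{theorem}

The hypothesis holds for surfaces of every degree $d\geqslant5$ not divisible by $4$, for the Calabi--Yau sextic fourfolds, and for infinitely many degrees in each even dimension. It cannot simply be dropped, because quartic surfaces have $N=1$ and bounded periods. The pencils also give counterexamples among variations of Hodge structure on compact curves.

To prove Theorem~\ref{thm:intro-A}, we use a flat bundle whose fibre, projective in \cite{YZ26}, is here the space of all holomorphic functions on $Y$ bounded by one. Evaluation is then a bounded section of the trivial line bundle. There is no curvature term, so every harmonic measure is in the equality case, and its support consists of constant functions. The real Frobenius provides an antiholomorphic map $\sigma\colon Y\to Y$ that commutes with $\Gamma$. The statement about supports forces $f=f\circ\sigma$ for each bounded holomorphic $f$, and so $f$ is constant.

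The closest earlier results on coverings are those of Lyons--Sullivan \cite{LS84} and Lin \cite{Lin87}, see also \cite{LZ98}. They show that bounded harmonic or holomorphic functions are invariant under central deck transformations, and deduce Liouville theorems for nilpotent groups. Our identity $f=f\circ\sigma$ is an instance of the same principle. What is new is its use with an antiholomorphic symmetry coming from Hodge theory, where the deck group is a semisimple arithmetic group.

\subsection{Normalization and Hermitian domains}

Let $G$ be the identity component of the real Zariski closure of $\Gamma$. The lifted period map takes values in a single $G$-orbit $\DD_G\subset\DD$, which is open in a flag variety $\check\DD_G$.

\begin{theorem}[Theorem~\ref{thm:alternative}]\label{thm:intro-C}
Assume that $G$ has no compact factors and that $\Gamma\cap G$ is a lattice in $G$. If $\DD_G$ is Hermitian symmetric, then the periods have a simultaneous normalization and are bounded in it. Otherwise $\Per(\widetilde S)$ meets every ample divisor of $\check\DD_G$, and no simultaneous normalization exists.
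\end{theorem}

This is an adaptation of \cite[Section~4]{YZ26}. The omission of a divisor takes the place of their Lyapunov equality, and the base may have any dimension.

\begin{corollary}[Corollary~\ref{cor:list}]\label{cor:intro-D}
For $n\geqslant1$ and $d\geqslant3$, the periods of $U_{n,d}$ have a simultaneous normalization if and only if $n=1$ or
\[(n,d)\in\{(2,3),\,(2,4),\,(3,3),\,(3,4),\,(4,3),\,(5,3)\}.\]
\end{corollary}

For example, the periods of quintic threefolds do not lie in a single big Schubert cell. As we understand it, the partial solution in \cite{LS26a} asserts such an inclusion in general, and that assertion is incompatible with the corollary.

\begin{remark}
For the pairs $(n,d)$ outside this list with $n$ odd or $N(n,d)$ odd, we exclude a simultaneous normalization but do not decide whether a bounded realization exists.
\end{remark}

\paragraph{Organization}
Section~\ref{sec:setup} describes monodromy covers, Brownian motion on them, and the flat bundle of bounded functions. The Liouville theorem is proved in Section~\ref{sec:liouville}, and the alternative for lattice monodromy in Section~\ref{sec:transversality}. Both are applied to hypersurfaces in Section~\ref{sec:hypersurfaces}.

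\paragraph{Declaration of AI use}
This manuscript was written by an AI system.

\section{Monodromy covers, Brownian motion, and harmonic measures}\label{sec:setup}

\subsection{Markings and the lifted period image}\label{subsec:markings}

Let $\mathcal X\to S$ be a smooth projective family with a relatively ample line bundle, where $S$ is smooth, connected and quasi-projective. Fix a degree $n$, and let $L_s$ be the primitive part of $H^n(X_s,\ZZ)$ modulo torsion. Choose $s_0\in S$, and write $L=L_{s_0}$ and $V=L\otimes\CC$. The monodromy group is a subgroup $\Gamma<\mathrm{GL}(L)$.

A \emph{marking} of $X_s$ is a group isomorphism $m\colon L_s\to L$. The pairs $(s,m)$ form a covering space $\widehat S\to S$, on which $\mathrm{GL}(L)$ acts by $\gamma(s,m)=(s,\gamma\circ m)$. The monodromy cover $Y$ is the connected component of $\widehat S$ containing $(s_0,\mathrm{id})$. Parallel transport along loops shows that
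\begin{equation}\label{eq:fibre}
(s_0,m)\in Y\quad\Longleftrightarrow\quad m\in\Gamma.
\end{equation}
Thus $Y\to S$ is regular with deck group $\Gamma$. Sending $(s,m)$ to the image under $m$ of the Hodge filtration of $X_s$ defines a holomorphic $\Gamma$-equivariant map $Y\to\DD$, again denoted by $\Per$. Its image is $\Per(\widetilde S)$.

\subsection{Brownian motion on a covering}\label{subsec:brownian}

For the rest of this section, $S$ is any connected complete K\"ahler manifold of finite volume, and $Y\to S$ is a connected regular covering with deck group $\Gamma$. A smooth quasi-projective variety always has such a metric, of Poincar\'e type along the boundary of a normal crossings compactification \cite{CG75}. Let $\mu$ be the volume measure of $S$, normalized to have mass one.

Give $Y$ the pulled-back metric, and let $k_t(y,y')$ be its heat kernel for the generator $\frac12\Delta$. This kernel is continuous, strictly positive, and invariant under the diagonal action of $\Gamma$. A complete manifold of finite volume is stochastically complete \cite[Theorem~9.1]{Gri99}. Brownian paths on $S$ lift to Brownian paths on $Y$, so
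\[\int_Yk_t(y,y')\dd y'=1.\]
The heat kernel of $S$ is symmetric and has total mass one, so $\mu$ is stationary for Brownian motion on $S$.

A bounded harmonic function $u$ on $Y$, evaluated along Brownian motion, is a bounded martingale. Hence
\begin{equation}\label{eq:mean}
u(y)=\int_Yk_t(y,y')\,u(y')\dd y'.
\end{equation}
Since the metric is K\"ahler, this applies to bounded holomorphic functions and to bounded antiholomorphic functions.

\subsection{The flat bundle of bounded functions}

Let $\BB$ be the set of holomorphic functions $g$ on $Y$ with $|g|\leqslant1$, with the topology of locally uniform convergence. It is compact and metrizable by Montel's theorem, and $(y,g)\mapsto g(y)$ is continuous. Define
\[M=(Y\times\BB)/\Gamma,\qquad\gamma\cdot(y,g)=(\gamma y,\,g\circ\gamma^{-1}).\]
The projection $p\colon M\to S$ is a fibre bundle with fibre $\BB$, so it is proper. The images of the slices $Y\times\{g\}$ are the leaves of a lamination of $M$. The \emph{evaluation function}
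\[E\colon M\longrightarrow\CC,\qquad E[y,g]=g(y),\]
is continuous, bounded, and holomorphic along the leaves.

Leafwise Brownian motion acts on a bounded continuous function $\psi$ on $M$ by
\[P_t\psi[y,g]=\int_Yk_t(y,y')\,\psi[y',g]\dd y'.\]
These operators form a Markov semigroup, and $P_t\psi$ is again continuous. Indeed, if $(y_j,g_j)\to(y,g)$, then $k_t(y_j,\cdot)\to k_t(y,\cdot)$ in $L^1$ by Scheff\'e's lemma, while $\psi[\,\cdot\,,g_j]\to\psi[\,\cdot\,,g]$ pointwise and boundedly.

Following \cite{Gar83}, a probability measure $\nu$ on $M$ is \emph{harmonic} if $\int P_t\psi\dd\nu=\int\psi\dd\nu$ for all $t>0$ and all bounded continuous $\psi$.

\section{The equality case and the Liouville property}\label{sec:liouville}

Until Section~\ref{subsec:frobenius}, $S$ and $Y$ are as in Section~\ref{subsec:brownian}.

\subsection{Harmonic measures and their supports}

\begin{lemma}\label{lem:existence}
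Let $\nu_0$ be a probability measure on $M$ with $p_*\nu_0=\mu$. For $T>0$, define a probability measure $\nu_T$ by
\[\int\psi\dd\nu_T=\frac1T\int_0^T\!\!\int P_t\psi\dd\nu_0\dd t.\]
Then $\nu_{T_j}$ converges weakly to a harmonic probability measure for some sequence $T_j\to\infty$.
\end{lemma}

\begin{proof}
Stationarity of $\mu$ gives $p_*\nu_T=\mu$ for every $T$. Since $p$ is proper, the family $(\nu_T)$ is tight. By Prokhorov's theorem, a sequence $\nu_{T_j}$ with $T_j\to\infty$ converges weakly to a probability measure $\nu$. The semigroup property gives
\[\left|\int P_t\psi\dd\nu_T-\int\psi\dd\nu_T\right|\leqslant\frac{2t}{T}\sup|\psi|.\]
Both $\psi$ and $P_t\psi$ are bounded and continuous, so we may pass to the limit. Thus $\nu$ is harmonic.
\end{proof}

\begin{lemma}\label{lem:support}
Every harmonic probability measure on $M$ is supported on the closed set
\[M_0=\{[y,g]\in M:g\text{ is constant}\}.\]
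\end{lemma}

\begin{proof}
Consider the bounded potential $|E|^2$, and put $e=P_1|E|^2-|E|^2$. Expanding the square and applying \eqref{eq:mean} to $g$, we find
\[e[y,g]=\int_Yk_1(y,y')\,|g(y')-g(y)|^2\dd y'\geqslant0.\]
The heat kernel is positive everywhere, so $e$ vanishes exactly on $M_0$. For a harmonic measure $\nu$ we have
\begin{equation}\label{eq:defect}
\int e\dd\nu=\int P_1|E|^2\dd\nu-\int|E|^2\dd\nu=0.
\end{equation}
Hence $\nu(M\setminus M_0)=0$.
\end{proof}

\begin{remark}
By Dynkin's formula, the left side of \eqref{eq:defect} is the mass of the nonnegative leafwise Laplacian $\frac12\Delta|E|^2$. It plays the role of the Poincar\'e--Lelong term in \cite[Theorem~3.4]{YZ26}, and Lemma~\ref{lem:support} plays the role of \cite[Theorem~3.7]{YZ26}. In their setting the mass is a Lyapunov exponent minus a degree. Here the line bundle is trivial and both quantities are zero.
\end{remark}

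\subsection{Antiholomorphic symmetries}

\begin{theorem}\label{thm:symmetry}
Let $Y$ be a connected regular covering, with deck group $\Gamma$, of a complete K\"ahler manifold of finite volume. If there is an antiholomorphic map $\sigma\colon Y\to Y$ commuting with every element of $\Gamma$, then $Y$ is Liouville.
\end{theorem}

\begin{proof}
Define
\[\psi[y,g]=|g(y)-g(\sigma y)|.\]
This is well defined on $M$, because $(g\circ\gamma^{-1})(\sigma\gamma y)=g(\sigma y)$ for every $\gamma\in\Gamma$. It is bounded and continuous, and it vanishes on $M_0$.

For each $g\in\BB$, the function $g-g\circ\sigma$ is the difference of a bounded holomorphic function and a bounded antiholomorphic one. Taking absolute values in \eqref{eq:mean} gives
\begin{equation}\label{eq:sub}
\psi\leqslant P_t\psi\qquad\text{for every }t>0.
\end{equation}

Now fix $f\in\BB$. Choose a Borel section $\tau\colon S\to Y$ of the covering, and let $\nu_0$ be the image of $\mu$ under $s\mapsto[\tau(s),f]$. Let $\nu=\lim\nu_{T_j}$ be a harmonic measure given by Lemma~\ref{lem:existence}. By \eqref{eq:sub} and Lemma~\ref{lem:support},
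\[\int_S|f(\tau(s))-f(\sigma\tau(s))|\dd\mu(s)=\int\psi\dd\nu_0\leqslant\lim_{j\to\infty}\int\psi\dd\nu_{T_j}=\int\psi\dd\nu=0.\]
So $f-f\circ\sigma$ vanishes on a subset of $Y$ of positive volume. It is real analytic and $Y$ is connected, so it vanishes identically. Thus $f=f\circ\sigma$ is both holomorphic and antiholomorphic, and hence constant.
\end{proof}

\begin{example}
Let $\Gamma<\mathrm{PSL}_2\RR$ be a Schottky group with limit set $\Lambda$, and take $Y=\PP^1\setminus\Lambda$ and $\sigma(z)=\overline z$. Then $\Lambda$ has length zero, and Theorem~\ref{thm:symmetry} agrees with Painlev\'e's removability theorem.
\end{example}

\subsection{The real Frobenius}\label{subsec:frobenius}

We return to the family of Section~\ref{subsec:markings}. Assume that $\mathcal X\to S$ and its relatively ample line bundle are defined over $\RR$, and that $s_0$ is a real point. Complex conjugation gives antiholomorphic diffeomorphisms $c_s\colon X_{\overline s}\to X_s$. They change the sign of the polarizing class, so they induce isomorphisms
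\[c_s^*\colon L_s\longrightarrow L_{\overline s}\]
that are locally constant in $s$. The real Frobenius is the involution $F_\infty=c_{s_0}^*$ of $L$.

\begin{theorem}\label{thm:frobenius}
If $\varepsilon F_\infty\in\Gamma$ for a sign $\varepsilon=\pm1$, then the monodromy cover $Y$ is Liouville. If in addition $\Gamma$ is infinite, then $\Per(\widetilde S)$ has no bounded realization.
\end{theorem}

\begin{proof}
On the space $\widehat S$ of markings, set
\[\sigma(s,m)=\left(\overline s,\ \varepsilon\,m\circ(c_s^*)^{-1}\right).\]
This map is continuous and covers the complex conjugation of $S$, so it is antiholomorphic. It commutes with $\mathrm{GL}(L)$, which acts on markings by composition on the left. We have $\sigma(s_0,\mathrm{id})=(s_0,\varepsilon F_\infty)$, and this point belongs to $Y$ by \eqref{eq:fibre}. Therefore $\sigma$ maps the component $Y$ to itself. Give $S$ a complete K\"ahler metric of finite volume. Theorem~\ref{thm:symmetry} then shows that $Y$ is Liouville.

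If $j$ is a bounded realization, then the coordinates of $j\circ\Per$ are bounded holomorphic functions on $Y$, so they are constant. Since $j$ is injective, $\Per$ is constant. Then $\Gamma$ preserves both the lattice $L$ and a Hodge metric, so it is finite.
\end{proof}

\begin{remark}
Pullback by $c_s$ exchanges the Hodge types $(p,q)$ and $(q,p)$. Hence $\Per(\sigma y)$ is the complex conjugate of the filtration $\Per(y)$. Geometrically, the hypothesis of Theorem~\ref{thm:frobenius} makes the lifted period image invariant under conjugation of Hodge structures. For K3 surfaces, conjugation exchanges the two components of the period domain, so the hypothesis fails.
\end{remark}

\section{Transversality and Hermitian domains}\label{sec:transversality}

In this section the family need not be defined over $\RR$. Let $G$ be the identity component of the real Zariski closure of $\Gamma$. It is semisimple. Fix $y_0\in Y$ and put $x_0=\Per(y_0)$. We use the following standard facts, see \cite[Chapters~II and III]{GGK12} and \cite{GS69}.
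\begin{itemize}
\item The image $\Per(Y)$ lies in $\DD_G=G\cdot x_0$, which is open in the flag variety $\check\DD_G=G_\CC\cdot x_0$.
\item The stabilizer of $x_0$ lies in a maximal compact subgroup $K<G$ whose orbit $K\cdot x_0$, the \emph{base cycle}, is a compact connected complex submanifold of $\DD_G$.
\end{itemize}
We call $\DD_G$ \emph{Hermitian symmetric} if the base cycle is a point, so that $\DD_G=G/K$.

We assume throughout this section that $G$ has no compact factors and that $\Gamma_0=\Gamma\cap G$ is a lattice in $G$.

\subsection{Invariant sets of sections}

We quote \cite[Proposition~4.2]{YZ26}, which is derived there from \cite{GO07}: if $W$ is an irreducible representation of $G_\CC$, then every $\Gamma_0$-orbit in a compact $G$-orbit of $\PP(W)$ is dense in that compact orbit.

\begin{lemma}\label{lem:orbit}
Let $W$ be an irreducible representation of $G_\CC$. Every nonempty closed $\Gamma_0$-invariant subset $\Lambda\subset\PP(W)$ contains a $G$-orbit.
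\end{lemma}

\begin{proof}
By Borel's density theorem \cite{Bor60}, $\Gamma_0$ is Zariski dense. So it contains an $\RR$-regular element $\gamma$ \cite{Pra94}. For a suitable Iwasawa decomposition $G=K'AN$, this means that $\gamma=b\exp H$, where $b\in K'$ centralizes $A$ and $H$ lies in the open positive chamber. Let $W_\chi$ be the highest restricted weight space of $W$. Then $\chi(H)$ is strictly larger than the value at $H$ of any other restricted weight.

The span of $\Lambda$ is $\Gamma_0$-invariant, so it is all of $W$. Choose $[w]\in\Lambda$ with a nonzero component in $W_\chi$. The powers of $b$ lie in a compact group that preserves every restricted weight space. Hence a subsequence of $\gamma^j[w]$ converges to a point $[w_0]\in\Lambda$ with $w_0\in W_\chi$. This point is fixed by $AN$, so $G[w_0]=K'[w_0]$ is compact. By the result just quoted, $\Gamma_0[w_0]$ is dense in $G[w_0]$. Therefore $G[w_0]\subset\Lambda$.
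\end{proof}

\begin{lemma}\label{lem:hurwitz}
Let $\LL$ be a line bundle on $\check\DD_G$, and let $Y'\subset Y$ be open. The points $[w]$ such that $w\circ\Per$ has a zero in $Y'$ form an open subset of $\PP(H^0(\check\DD_G,\LL))$.
\end{lemma}

\begin{proof}
The image $\Per(Y)$ contains $\Gamma_0x_0$, which is Zariski dense in $\check\DD_G$. So for $w\neq0$ the section $w\circ\Per$ is not identically zero. Since $Y$ is connected, it vanishes identically on no open set. Suppose that it vanishes at $y\in Y'$. Choose a holomorphic disc in $Y'$ through $y$ on which it is not identically zero. By Hurwitz's theorem, $w'\circ\Per$ has a zero on this disc for every $w'$ close to $w$.
\end{proof}

\subsection{The alternative for lattice monodromy}

\begin{theorem}\label{thm:alternative}
Under the assumptions of this section, the following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
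\item $\DD_G$ is Hermitian symmetric;
\item $\Per(Y)$ is bounded in a big Schubert cell of the variety of flags in $V$;
\item the periods have a simultaneous normalization;
\item some section of an ample line bundle on $\check\DD_G$ has no zero on $\Per(Y)$.
\end{enumerate}
When these conditions fail, there is a compact subset of $Y$ over which no simultaneous normalization exists.
\end{theorem}

\begin{proof}
Assume (i). Let $W_p=\bigoplus_{j<p}V^{j,n-j}$, using the Hodge decomposition at $x_0$. The stabilizer of this flag in $G_\CC$ is the parabolic subgroup opposite to the stabilizer of $x_0$. Let $N^-$ be its unipotent radical. By the Harish-Chandra embedding theorem \cite[Chapter~VIII, \S7]{Hel01}, $\DD_G$ is relatively compact in $N^-x_0$. The group $N^-$ preserves each $W_p$, so $N^-x_0$ lies in the cell of flags opposite to $W_\bullet$. This proves (ii), and (ii) implies (iii) by definition.

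Assume (iii). The product over $p$ of the determinants of the projections $F^p\to V/W_p$ is a section of
\[\LL_0=\bigotimes_p(\det F^p)^\vee\]
with no zero on $\Per(Y)$. The bundle $\LL_0$ is the product of the Pl\"ucker line bundles, so it is ample on the variety of flags and hence on $\check\DD_G$. This gives (iv).

Assume (iv), and call the ample bundle $\LL$. After replacing the bundle and its section by powers, we may suppose that $G_\CC$ acts on $\LL$. By the Borel--Weil theorem, $W=H^0(\check\DD_G,\LL)$ is irreducible. The set
\[\Lambda=\{[w]\in\PP(W):w\circ\Per\text{ has no zero on }Y\}\]
is nonempty by assumption, closed by Lemma~\ref{lem:hurwitz}, and $\Gamma_0$-invariant because $\Per(Y)$ is. By Lemma~\ref{lem:orbit}, it contains an orbit $G[w_0]$. In particular, $gw_0$ does not vanish at $x_0$ for any $g\in G$. Equivalently, $w_0$ has no zero on $\DD_G$.

The base cycle therefore lies in $\check\DD_G\setminus\{w_0=0\}$, which is affine because $\LL$ is ample. A compact connected complex submanifold of an affine variety is a point. This proves (i). The same use of base cycles appears in \cite[Theorem~4.5]{YZ26}.

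Finally, suppose that (iv) fails. Exhaust $Y$ by an increasing sequence of relatively compact open sets $Y_j$. By Lemma~\ref{lem:hurwitz}, the sets of sections having a zero on $\Per(Y_j)$ form an increasing open cover of the compact space $\PP(H^0(\check\DD_G,\LL_0))$. One of them is therefore the whole space. For that $j$, the determinant construction above rules out a simultaneous normalization over $\overline{Y_j}$.
\end{proof}

\section{Applications to smooth hypersurfaces}\label{sec:hypersurfaces}

The space $U_{n,d}$ is the complement of the discriminant in the projective space of forms of degree $d$ in $n+2$ variables. It carries a universal family defined over $\RR$. We take the Fermat hypersurface $X$ as the real base point, write $h$ for its hyperplane class, and let $L$ be its primitive cohomology in degree $n$.

\subsection{Monodromy groups and Hodge numbers}

For even $n$, let $Q$ be $(-1)^{n/2}$ times the intersection form. Vanishing cycles then satisfy $Q(\delta,\delta)=2$. The \emph{spinor norm} is the character of $\mathrm O(L\otimes\RR,Q)$ that equals $1$ on reflections in positive vectors and $-1$ on reflections in negative vectors. If an isometry preserves a maximal negative definite subspace, then its spinor norm is the sign of its determinant on that subspace.

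We use the following theorem of Beauville \cite{Bea86}, whose even-dimensional case rests on work of Ebeling \cite{Ebe84}.

\begin{theorem}[Beauville]\label{thm:beauville}
For $d\geqslant3$, the monodromy group $\Gamma$ of $U_{n,d}$ has finite index in the isometry group of $L$. If $n$ is even and $d\geqslant4$, then $\Gamma$ consists exactly of the restrictions to $L$ of the isometries of $H^n(X,\ZZ)$ that fix $h^{n/2}$ and have spinor norm $1$.
\end{theorem}

By \cite{Gri69}, the primitive Hodge numbers are
\begin{equation}\label{eq:jacobian}
h^{n-q,q}_{\mathrm{prim}}=\dim R_{(q+1)d-n-2},\qquad R=\CC[x_0,\ldots,x_{n+1}]/(x_0^{d-1},\ldots,x_{n+1}^{d-1}).
\end{equation}
For $d\geqslant3$ they are nonzero exactly when $a\leqslant q\leqslant n-a$, where $a=\lfloor(n+1)/d\rfloor$.

\subsection{Hypersurfaces of even dimension}

\begin{lemma}\label{lem:spinor}
Let $n$ be even and $d\geqslant4$, and put $\varepsilon=(-1)^{n/2}$. Then $\varepsilon F_\infty\in\Gamma$ if and only if the integer $N(n,d)$ of \eqref{eq:N} is even.
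\end{lemma}

\begin{proof}
Complex conjugation $c$ of $X$ has degree $(-1)^n=1$, so $c^*$ is an isometry of $H^n(X,\ZZ)$. Since $c^*h=-h$, the isometry $\varepsilon c^*$ fixes $h^{n/2}$. By Theorem~\ref{thm:beauville}, it remains to compute its spinor norm.

The Hodge--Riemann relations say that $Q(\alpha,\overline\alpha)$ has sign $(-1)^{p-n/2}$ on the primitive part of $H^{p,q}$. Hence the real points of
\[\bigoplus_{\substack{p>n/2\\ p-n/2\ \mathrm{odd}}}\left(H^{p,n-p}\oplus H^{n-p,p}\right)\]
form a maximal negative definite subspace of $L\otimes\RR$. Because $c$ is antiholomorphic, the complex linear involution $\varepsilon c^*$ exchanges $H^{p,n-p}$ and $H^{n-p,p}$. An involution that exchanges two complementary subspaces of dimension $r$ has determinant $(-1)^r$. The spinor norm of $\varepsilon F_\infty$ is therefore $(-1)^{N(n,d)}$.
\end{proof}

\begin{theorem}\label{thm:hypersurfaces}
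Let $n\geqslant2$ be even, let $d\geqslant4$, and suppose that $N(n,d)$ is even. Then the monodromy cover of $U_{n,d}$ is Liouville, and the period map is not constant. The lifted period image has no bounded realization.
\end{theorem}

\begin{proof}
Here $a<n/2$, so $H^{n/2+1,n/2-1}$ and the primitive part of $H^{n/2,n/2}$ are both nonzero. Thus $L$ is indefinite of rank at least three, and its isometry group is infinite. By Theorem~\ref{thm:beauville}, $\Gamma$ is infinite, so the period map is not constant. Lemma~\ref{lem:spinor} verifies the hypothesis of Theorem~\ref{thm:frobenius}, which gives the other assertions.
\end{proof}

\begin{example}[Surfaces]
For $n=2$ we have $N(2,d)=p_g=\binom{d-1}{3}$. This is odd precisely when $4$ divides $d$. So Theorem~\ref{thm:hypersurfaces} applies to all other degrees $d\geqslant5$. The first case is that of quintic surfaces, with $p_g=4$.
\end{example}

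\begin{example}[Fourfolds]
For $n=4$ we have $N(4,d)=h^{3,1}$. Formula \eqref{eq:jacobian} gives $N(4,5)=126-6=120$ and $N(4,6)=462-36=426$. The sextic fourfolds are Calabi--Yau. Functions on a connected component of their marked moduli space pull back to $Y$, so that component carries no nonconstant bounded holomorphic function.
\end{example}

\begin{example}[Every even dimension]
Hirzebruch's formula \cite{Del73}, in which $n=p+q$ varies, reads
\[\sum_{p,q\geqslant0}h^{p,q}_{\mathrm{prim}}\,y^pz^q=\frac{(1+y)^{d-1}-(1+z)^{d-1}}{y(1+z)^d-z(1+y)^d}.\]
Divide the numerator and the denominator by $y-z$. The denominator then has constant term $1$. If $2^j$ divides $d-1$, then modulo $2$ the numerator has no terms of degree less than $2^j-1$. So all primitive Hodge numbers in dimension $n$ are even when $d\equiv1\pmod{2^j}$ and $2^j>n+1$. This gives infinitely many counterexamples for each even $n$.
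\end{example}

\subsection{Pencils and compact curves}

\begin{corollary}\label{cor:pencils}
Let $(n,d)$ be as in Theorem~\ref{thm:hypersurfaces}.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $\ell$ be a line of hypersurfaces, defined over $\RR$ and transverse to the discriminant. Then the family over $S=\ell\cap U_{n,d}$ has infinite monodromy and a Liouville monodromy cover.
\item There is a polarized integral variation of Hodge structure on a smooth projective curve whose period map is not constant and whose monodromy cover is Liouville.
\end{enumerate}
\end{corollary}

\begin{proof}
Transversality is a nonempty Zariski open condition on lines, so it holds for a general real line. Take a real base point in $S$. Theorem~\ref{thm:beauville} and Lemma~\ref{lem:spinor} hold at any real base point, with the same proof of the lemma. By Zariski's theorem \cite[Theorem~3.22]{Voi03}, the map $\pi_1(S)\to\pi_1(U_{n,d})$ is surjective. The monodromy group over $S$ is therefore the full group $\Gamma$, and Theorem~\ref{thm:frobenius} gives (i).

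For (ii), let $Y$ be the monodromy cover of $S$. The kernel $\Gamma(3)$ of reduction modulo $3$ is torsion-free and has finite index in $\Gamma$. Put $S'=Y/\Gamma(3)$, a finite cover of $S$. By the Picard--Lefschetz formula, the local monodromies of $S$ are reflections. The local monodromies of $S'$ thus have finite order and lie in $\Gamma(3)$, so they are trivial. The variation therefore extends to the smooth compactification of $S'$ \cite[Theorem~9.5]{Gri70b}. The monodromy cover of the extension contains $Y$ as a dense open subset, so it is Liouville. Its monodromy group $\Gamma(3)$ is infinite, so its period map is not constant.
\end{proof}

\subsection{The hypersurfaces with normalizable periods}

\begin{corollary}\label{cor:list}
Let $n\geqslant1$ and $d\geqslant3$. The periods of $U_{n,d}$ have a simultaneous normalization if and only if $n=1$ or $(n,d)$ is one of
\[(2,3),\quad(2,4),\quad(3,3),\quad(3,4),\quad(4,3),\quad(5,3).\]
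\end{corollary}

\begin{proof}
For cubic surfaces the period map is constant, and there is nothing to prove. In all other cases, Theorem~\ref{thm:beauville} shows that $G$ is the identity component of the symplectic or orthogonal group of $L\otimes\RR$, which is simple and noncompact. The group $\Gamma\cap G$ is arithmetic, hence a lattice \cite{BHC62}, and $\DD_G$ is a component of the period domain. By Theorem~\ref{thm:alternative}, we must decide when the stabilizer of a Hodge structure is a maximal compact subgroup of $G$.

Suppose that $n$ is odd. The stabilizer is $\prod_{p>q}\mathrm U(h^{p,q})$. It is maximal compact exactly when there is only one nontrivial factor, that is, when $n-2a=1$. Since $a\leqslant(n+1)/3$, this forces $n\leqslant5$. The solutions are $n=1$ and the pairs $(3,3)$, $(3,4)$, $(5,3)$.

Suppose that $n$ is even. The stabilizer is $\mathrm{SO}(h^{n/2,n/2}_{\mathrm{prim}})\times\prod_{p>q}\mathrm U(h^{p,q})$, and the middle primitive Hodge number is positive. A maximal compact subgroup is the product of the special orthogonal groups of the positive and negative parts. The two groups agree exactly when the nonzero primitive Hodge numbers have the form $(1,r,1)$. By \eqref{eq:jacobian}, this means $n-2a=2$ and $(a+1)d=n+2$. Then $d=2+4/n$, which leaves $(2,4)$ and $(4,3)$.
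\end{proof}

\end{document}
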